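\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Dual complexes and the ends of Allen--Cahn solutions on the Euclidean plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $k\ge 3$ the Allen--Cahn equation $\Delta u=u^3-u$ has a bounded solution on the plane with finite Morse index and $2k$ ends whose directions do not split into pairs of opposite vectors. Consequently, a limit of solutions with bounded energy and bounded index can be a geodesic net that is not a union of geodesics.

This answers in the negative the question whether the theorem of Y.~Liu and J.~Wei on the ends of solutions of the elliptic sine-Gordon equation extends to the classical double-well potential. The proof carries the dual complexes of geodesic nets from [FGKN] over to solutions of the equation.
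\end{abstract}

\maketitle

\section{Introduction}

Let $W(u)=\frac14(1-u^2)^2$. In this paper a \emph{solution} is a function $u:\R^2\to(-1,1)$ satisfying the Allen--Cahn equation
\begin{equation}\label{AC}
\Delta u=W'(u)=u^3-u,
\end{equation}
and $\Gamma$ denotes its zero set. Solutions are diffuse counterparts of geodesic nets. By a theorem of J.~Hutchinson and Y.~Tonegawa [HT], critical points of $\int\frac\varepsilon2|\nabla u|^2+\frac1\varepsilon W(u)$ with bounded energy on a surface concentrate, as $\varepsilon\to0$, on a stationary geodesic net with integer weights. Solutions on the whole plane are the local models for this process.

An edge is modelled by a \emph{one-dimensional} solution $g(\nu\cdot X+b)$, where $|\nu|=1$ and $g(t)=\tanh(t/\sqrt2)$. Its energy per unit length is
\[
\sigma=\int_{\R}(g')^2=\int_{-1}^1\sqrt{2W}.
\]
A vertex is modelled by a solution of the following kind (cf. [DKP]).

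\begin{definition}
A solution $u$ \emph{has $2k$ ends} if there are $2k$ half-lines with distinct unit direction vectors $f_1,\dots,f_{2k}$ such that:
(1) outside a compact set, $\Gamma$ consists of $2k$ curves asymptotic to these half-lines;
(2) along each half-line, the translates of $u$ converge to a one-dimensional solution vanishing on it.
The vectors $f_i$ are called the \emph{ends} of $u$. They \emph{come in opposite pairs} if the set $\{f_1,\dots,f_{2k}\}$ is invariant under $f\mapsto-f$.
\end{definition}

Such solutions have finite Morse index ([KLP], Theorem 2.8). Conversely, every nonconstant solution of finite Morse index is of this kind ([W], [WW]). The ends satisfy the balancing condition $\sum f_i=0$. For $k=2$ this forces them to come in opposite pairs, but for $k\ge3$ it does not.

\smallskip\noindent
{\bf Question.} Do the ends of a solution of finite Morse index always come in opposite pairs?
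\smallskip

Y.~Liu and J.~Wei [LW] used integrability to classify the solutions of finite index for the sine-Gordon potential $1+\cos u$. For that potential the answer is yes. O.~Chodosh and C.~Mantoulidis [CM] built on this fact to prove that the $p$-widths of a surface are realized by closed immersed geodesics rather than by general nets.

For other potentials, [LW] describes the classification as largely open. Mantoulidis [Ma] obtained immersed geodesics for general potentials when the index is at most one. He remarked, without an example, that limits of higher index are not necessarily immersed. The solutions of \eqref{AC} constructed in [DKPW] and [KLPW] have ends that are opposite up to a small error. To our knowledge, it was not known whether this error is ever nonzero.

Our main theorem answers the question for equation \eqref{AC}.

\begin{theorem}
For every $k\ge3$ there is a solution of \eqref{AC} with $2k$ ends that do not come in opposite pairs.
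\end{theorem}

Take $k=3$ and consider the functions $u(X/\varepsilon)$. This gives:

\begin{corollary}
There are solutions of $\varepsilon^2\Delta u=W'(u)$ in the unit disc, with energy and Morse index bounded independently of $\varepsilon$, that concentrate as $\varepsilon\to0$ on six radii of weight one which do not form three diameters.
\end{corollary}

Theorem 1 follows from a quantitative statement about solutions that resemble a union of lines. An \emph{arrangement} is a family of lines $\ell_0,\dots,\ell_{k-1}$, no two parallel and no three concurrent. It divides the plane into faces, edges and crossings.

\begin{definition}
A sequence $u_j$ of solutions with $2k$ ends is \emph{modelled} on an arrangement of $k$ lines, with scales $L_j\to\infty$, if the sets $L_j^{-1}\{u_j=0\}$ converge to the union of the lines, locally in the Hausdorff sense.
\end{definition}

The end-to-end construction of M.~Kowalczyk, Y.~Liu, F.~Pacard and J.~Wei supplies such sequences. We need only the following weak form of their main theorem.

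\begin{theoremA}[{[KLPW]}]
Let $k\ge3$. For a dense set of arrangements of $k$ lines there is a sequence of solutions of \eqref{AC} modelled on the arrangement.
\end{theoremA}

\begin{definition}
An arrangement is \emph{pinched} if the following holds after a similarity, which we always assume to have been made.

(a) The line $\ell_0$ is the $x$-axis. The lines $\ell_1,\ell_2$ cross it at $(-\frac12,0)$ and $(\frac12,0)$, and make angles less than $10^{-3}$ with the $y$-axis. No other line passes within distance $2$ of the edge $E_0$ joining these two points.

(b) Every edge $E\ne E_0$ contains a point $X_E$ with this property: the rectangle centered at $X_E$, of length $2$ along $E$ and width $0.99$, is at distance greater than $0.49$ from all lines except the one containing $E$.
\end{definition}

Pinched arrangements form an open set, and this set is nonempty. For $k=3$, condition (a) implies (b). Indeed, on the four edges of $\ell_1,\ell_2$ that end on $\ell_0$ take $X_E$ at distance $2$ from $\ell_0$, and on the other edges take it far away. For $k>3$, choose $k-3$ more generic lines and move them away from the origin by a homothety with a large ratio $t$. Then every edge, except the three sides of the triangle $\ell_0\ell_1\ell_2$, contains a point at distance of order $t$ from the other lines.

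\begin{theorem}
Let $u_j$ be modelled on a pinched arrangement with scales $L_j$. Then the $2k$ ends of $u_j$ converge to the $2k$ directions of the lines. There are constants $c,C>0$ such that, for all large $j$, the two ends $f,f'$ that converge to the directions of $\ell_1$ satisfy
\[
c\,e^{-1.23L_j}\le|f+f'|\le C\,e^{-1.21L_j}.
\]
\end{theorem}

For large $j$ the only end that could be equal to $-f$ is $f'$. So Theorem 2 and Theorem A imply Theorem 1.

\smallskip\noindent
{\bf Remarks.} 1. The two exponents enclose $\sqrt{3/2}=1.2247\ldots$, whose origin is explained in section 2.2.

\noindent
2. The proof of Theorem 2 uses nothing about how the solutions were constructed.

\noindent
3. Our examples are close to configurations with opposite ends. We do not determine which balanced configurations occur. Also, Corollary 1 is local, and we make no claim about closed surfaces.

\section{Main ideas and outline of the paper}

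\subsection{From nets to solutions}
I.~Frolov, D.~Gorodkov, D.~Korshunov and A.~Nabutovsky [FGKN] attach a \emph{dual complex} to a planar geodesic net, in the spirit of the Maxwell--Cremona correspondence. Each face becomes a point. Each edge becomes a perpendicular segment whose length is its weight, and each vertex becomes a convex polygon. They bound the number of vertices of the net by comparing the side lengths, areas and perimeters of these polygons.

We apply the same idea to solutions. The stress tensor of $u$ is encoded by a convex function $U$. This function and its convexity are known; see [G], [Sm], [W]. The map $\nabla U$ plays the role of the passage to the dual complex. Its image lies in a polygon $\Pi$ whose sides have length $\sigma$ and are perpendicular to the ends. When $u$ resembles an arrangement, $\nabla U$ is almost constant on each face. We obtain a complex with one quadrilateral for each crossing.

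If all edges of this complex had length exactly $\sigma$, all quadrilaterals would be rhombi. The edges dual to one line would then be parallel. For a net, the lengths of the dual edges are exact integers. For a solution they are only approximate multiples of $\sigma$, and we measure the error. In the pinched case the edge dual to $E_0$ is too long, and its excess is much larger than all other errors. Hence the quadrilateral at $\ell_0\cap\ell_1$ is not a parallelogram, and $\ell_1$ is bent.

\subsection{Why one dual edge is too long}
The linearization of \eqref{AC} at $g$ involves the P\"oschl--Teller operator
\[
S=-\frac{d^2}{dy^2}+W''(g)=-\frac{d^2}{dy^2}+2-\frac{3}{\cosh^2(y/\sqrt2)}.
\]
Its spectrum is $\{0,\frac32\}\cup[2,\infty)$. The two eigenvalues are simple, with eigenfunctions $g'$ and $\psi=\sqrt2\,g'\sinh(y/\sqrt2)$. The second one is the \emph{internal mode}. It is absent for the sine-Gordon potential, and in physics it has long been linked to inelastic collisions of kinks [CSW].

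Heuristically, the two crossings at the endpoints of $E_0$ interact through this mode with strength $e^{-\sqrt{3/2}\,L}$. All other interactions are at most of order about $e^{-\sqrt2L}$. The difficulty is to show that the amplitude of the mode is not zero, since the solution near a crossing is not explicit.

We overcome it with the discrepancy $P=W(u)-\frac12|\nabla u|^2$. This function is positive, and in dimension two it solves a linear elliptic equation. A dual cell has definite area, so $P$ cannot be exponentially small throughout a neighbourhood of a crossing. The maximum principle then prevents $P$ from decaying along $E_0$ faster than the internal mode does.

\subsection{Plan of the remaining sections}
Section 3 constructs the dual complex of a solution. Section 4 proves Theorem 2 modulo lemmata 5 and 6, which estimate the lengths of the dual edges. These lemmata are proved in section 5. The proof of Lemma 6 uses a lower bound for $P$, which is established in section 6.

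\section{Dual complexes of solutions}

\subsection{Two pointwise estimates}
Put $v=1-u^2$ and $P=W(u)-\frac12|\nabla u|^2$. Modica's inequality [Mo] says that every solution satisfies $P\ge0$, that is, $|\nabla u|\le v/\sqrt2$. The last assertion of the next lemma is due to Caffarelli, Garofalo and Seg\`ala [CGS].

\begin{lemma}
There is an absolute constant $C_0\ge1$ such that every solution satisfies $|\nabla P|\le C_0P$ and $|D^2u|\le C_0v$. Either $P>0$ everywhere, or $u$ is one-dimensional.
\end{lemma}

\begin{proof}
Write $u=g(z)$ and $h=1-|\nabla z|^2$. Then $P=v^2h/4$, so $0\le h\le1$. Equation \eqref{AC} becomes $\Delta z=-\sqrt2\,uh$. Since $\nabla z$ and $\Delta z$ are bounded, elliptic regularity bounds $D^2z$ and $D^3z$ by absolute constants. This gives $|D^2u|\le Cv$.

We have
\[
\Delta h=-2|D^2z|^2+2\sqrt2\,\nabla z\cdot\nabla(uh).
\]
Where $h\le\frac12$, the $2\times2$ matrix $D^2z$ is determined by its trace and by the vector $D^2z\,\nabla z=-\frac12\nabla h$. Hence $|D^2z|\le C(h+|\nabla h|)$ there. As $D^2z$ is bounded, also $|\Delta h|\le C(h+|\nabla h|)$.

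So in a disc of fixed radius around any point where $h\le\frac14$, the function $h$ solves a linear elliptic equation with bounded coefficients. The Harnack inequality and the interior gradient estimate give $|\nabla h|\le Ch$ at such a point. At all other points this inequality is trivial. Since $|\nabla v|\le\sqrt2\,v$, we obtain $|\nabla P|\le C_0P$.

If $P$ vanishes somewhere, it therefore vanishes identically. Then $D^2z=0$, and $u$ is one-dimensional.
\end{proof}

\begin{lemma}
Every solution satisfies $v(X)\le C\exp(-1.413\dist(X,\Gamma))$, with an absolute constant $C$.
\end{lemma}

\begin{proof}
Suppose that $u$ has no zeros in the closed disc of radius $R\ge3$ around $X$, say $u>0$ there. Let $\varphi$ be the first Dirichlet eigenfunction of the disc, with $\varphi(X)=\max\varphi=1$. Its eigenvalue is $\lambda<6/R^2$. At an interior minimum of $u/\varphi$ we have $-v=\Delta u/u\ge-\lambda$. So the minimum is at least $\sqrt{1-\lambda}$, and $v(X)\le6/R^2$.

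Next, $\Delta v=2u^2v-2|\nabla u|^2\ge(2-3v)v$. Therefore $\Delta v\ge1.999\,v$ at distance at least $R_0$ from $\Gamma$, for an absolute $R_0$. In the disc of radius $\dist(X,\Gamma)-R_0$ around $X$, compare $v$ with the radial solution of $\Delta w=1.999\,w$ that equals $1$ on the boundary. The lemma follows because $\sqrt{1.999}>1.413$.
\end{proof}

\subsection{The dual polygon}
By \eqref{AC}, the rows of the symmetric matrix $P\,\mathrm{Id}+\nabla u\otimes\nabla u$ are curl-free. So this matrix is the Hessian of a function $U$, unique up to an affine summand. In any Cartesian coordinates,
\begin{equation}\label{hess}
U_{xy}=u_xu_y,\qquad U_{yy}=W(u)+\tfrac12u_y^2-\tfrac12u_x^2 .
\end{equation}
The eigenvalues of $D^2U$ are $P$ and $P+|\nabla u|^2$. Hence $U$ is convex, and
\begin{equation}\label{det}
|D^2U|\le\tfrac12v^2,\qquad P^2\le\det D^2U\le\tfrac12P .
\end{equation}
If $P>0$, then $\nabla U$ is injective, and the area of $\nabla U(B)$ equals $\int_B\det D^2U$. For the solution $g(\nu\cdot X)$, the image of $\nabla U$ is a segment of length $\sigma$ parallel to $\nu$.

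\begin{lemma}
Let $u$ have $2k\ge4$ ends $f_1,\dots,f_{2k}$, ordered counterclockwise. Then the image of $\nabla U$ is contained in a convex $2k$-gon $\Pi$ whose consecutive sides are the vectors $\sigma f_i^\perp$. In particular, the perimeter of $\Pi$ is $2k\sigma$.
\end{lemma}

\begin{proof}
By Lemma 2 and \eqref{det}, $D^2U$ decays exponentially in every closed sector that avoids the directions $f_i$. So $\nabla U$ has a limit $B_i$ at infinity in the open sector between $f_i$ and $f_{i+1}$.

Fix a small $c>0$. Integrate $D^2U$ along a segment of length $ct$ that is perpendicular to the $i$th half-line and centered at its point at distance $t$ from the origin. As $t\to\infty$, Definition 1, Lemma 2 and dominated convergence give $B_i-B_{i-1}=\sigma f_i^\perp$. Thus the $B_i$ are the vertices of a convex polygon $\Pi$ with the stated sides.

If $\omega$ lies in the $i$th sector, then convexity gives $\nabla U(X)\cdot\omega\le B_i\cdot\omega$ for every $X$. Hence $\nabla U(X)\in\Pi$.
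\end{proof}

\subsection{Solutions modelled on an arrangement}
From now on $u=u_j$ is modelled on a pinched arrangement with scales $L=L_j$. We omit the index $j$ and assume it to be large. The notation $A\lesssim B$ means $A\le CB$ with $C$ independent of $j$ and of the point under consideration. It suffices to prove Theorem 2 along a subsequence of each given subsequence, so we pass to subsequences freely. We normalize $U$ by $U(0)=0$, $\nabla U(0)=0$.

\begin{lemma}
(a) The functions $U(L\,\cdot)/L$ converge locally uniformly to a convex function $\bar U$ that is affine on each face. Across each edge, $\nabla\bar U$ jumps by $\sigma$ times the unit normal.

(b) Let $Q$ be a closed rectangle that has an axis of symmetry in an edge $E$ and meets no other line. Take this axis as the $x$-axis. Then $\Gamma\cap LQ$ is a graph $y=q(x)$ running across $LQ$, with $q=o(L)$ and $q'=o(1)$. Moreover, $u(x+x',q(x)+y')\to\pm g(y')$ in $C^2_{\rm loc}$, uniformly in $x$.
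\end{lemma}

\begin{proof}
The functions $U(L\,\cdot)/L$ are convex, and they are uniformly Lipschitz by Lemma 3. So a subsequence converges to a convex function $\bar U$. By Lemma 2 and \eqref{det}, their Hessians tend to zero on compact subsets of faces. Thus $\bar U$ is affine on each face, and $\nabla\bar U$ jumps across each edge by a nonnegative multiple of the normal. The four jumps around a crossing add up to zero. Hence the multiple is the same for all edges of one line $\ell_i$; call it $m_i$.

Let $X_j\in\Gamma$ be any points such that $X_j/L$ tends to an interior point of an edge of $\ell_i$. Such points exist by Definition 2. Let $B$ be a disc of fixed radius around $X_j$. By convexity, $\nabla U(B)$ lies within $o(1)$ of the subdifferential of $\bar U$ at the limit point. This is a segment of length $m_i$ normal to $\ell_i$. So the area of $\nabla U(B)$ tends to zero, and $\int_BP^2\to0$ by \eqref{det}.

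By Lemma 1, every limit of the translates $u(X_j+\cdot)$ has the form $g(\nu\cdot X)$. Its dual segment $\sigma\nu$ must fit into the segment above. Therefore $\nu$ is normal to $\ell_i$, and $m_i\ge\sigma$.

The gradients of $\bar U$ on the unbounded faces are the vertices of a convex polygon $Z$. For each $i$ it has two sides of length $m_i$ normal to $\ell_i$. Since $Z$ is a limit of convex polygons contained in $\Pi$, we have $2\sum m_i\le2k\sigma$. Hence $m_i=\sigma$ for all $i$, which proves (a).

Apply the preceding discussion to the zeros in a slightly larger rectangle than $LQ$. They lie within $o(L)$ of the axis, and near each of them $u$ is close to a translate of $\pm g(y)$. So they form graphs of slope $o(1)$ running across the rectangle, and there is at least one such graph. Two different graphs would be at a distance tending to infinity. Each would contribute $\sigma-o(1)$ to the integral of $U_{yy}\ge0$ over a vertical section of $LQ$. By (a) this integral tends to $\sigma$, so there is only one graph.
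\end{proof}

We can now define the dual complex. By Definition 3(b), every face $F$ contains a point $X_F$ at distance greater than $0.49$ from all the lines. Fix such points.

\begin{definition}
The \emph{dual vertex} of a face $F$ is $A_F=\nabla U(LX_F)$. The \emph{dual edge} of an edge $E$ separating $F$ from $F'$ is $E^*=A_F-A_{F'}$. We orient all edges dual to one line in the same way. The \emph{dual cell} of a crossing is the quadrilateral formed by the dual vertices of the four adjacent faces.
\end{definition}

By Lemma 4, $E^*$ converges to $\sigma$ times a unit normal of $E$. Each dual cell converges to a nondegenerate rhombus.

\section{Proof of Theorem 2 modulo lemmata 5 and 6}

Put $\epsilon=e^{-1.38L}$.

\begin{lemma}
For $E\ne E_0$ we have $\bigl||E^*|-\sigma\bigr|\lesssim\epsilon$. Also, $\bigl||E_0^*|-\sigma\bigr|\lesssim e^{-1.21L}$.
\end{lemma}

\begin{lemma}
$|E_0^*|-\sigma\gtrsim e^{-1.23L}$.
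\end{lemma}

\subsection{The cells along $\ell_1$}
Let $A_1A_2A_3A_4$ be a dual cell, and put $V=A_2+A_4-A_1-A_3$. Up to sign, $V$ is the difference of the vectors of either pair of opposite sides. We have
\[
2(A_3-A_1)\cdot V=|A_2-A_1|^2-|A_2-A_3|^2+|A_4-A_1|^2-|A_4-A_3|^2,
\]
and there is a similar identity for the other diagonal. The diagonals converge to linearly independent vectors. So if all four sides have length $\sigma+O(\beta)$, then $|V|\lesssim\beta$.

By Lemma 5, $|V|\lesssim\epsilon$ at every crossing on $\ell_1$ except $\ell_0\cap\ell_1$. At that crossing $|V|\lesssim e^{-1.21L}$. There one pair of opposite sides consists of $E_0^*$ and a side of length $\sigma+O(\epsilon)$. Hence $|V|\gtrsim e^{-1.23L}$ by Lemma 6.

Let $E'$ and $E''$ be the two unbounded edges of $\ell_1$. Adding up the contributions of all crossings on $\ell_1$, we get
\begin{equation}\label{bent}
e^{-1.23L}\lesssim|E'^*-E''^*|\lesssim e^{-1.21L}.
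\end{equation}

\subsection{The boundary of the dual complex}
It remains to compare the dual complex with $\Pi$. Let $\Pi'$ be the polygon formed by the dual vertices of the $2k$ unbounded faces. It converges to the polygon $Z$ from the proof of Lemma 4, so it is convex. It is contained in $\Pi$, and its perimeter is $2k\sigma+O(\epsilon)$ by Lemma 5.

Let $h_\Pi\ge h_{\Pi'}$ be the two support functions. Cauchy's formula for the perimeter gives
\begin{equation}\label{cauchy}
\int_{S^1}(h_\Pi-h_{\Pi'})\lesssim\epsilon .
\end{equation}
In particular $\Pi\to Z$. Both polygons have exactly $2k$ vertices. So for each unbounded face $F$, exactly one vertex $B_F$ of $\Pi$ has the same limit as $A_F$. By Lemma 3, the ends of $u$ converge to the directions of the lines.

Fix an arc of directions $\omega$ compactly contained in the interior of the normal cone of $Z$ at the limit of $A_F$. On this arc, $h_\Pi-h_{\Pi'}=(B_F-A_F)\cdot\omega$. The integrand in \eqref{cauchy} is nonnegative, so $|B_F-A_F|\lesssim\epsilon$.

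Thus $E'^*$ and $E''^*$ are within $O(\epsilon)$ of the sides of $\Pi$ that correspond to $f$ and $f'$. This means that $|E'^*-E''^*|=\sigma|f+f'|+O(\epsilon)$. Now \eqref{bent} gives Theorem 2. \qed

\section{Lengths of the dual edges}

\subsection{Coordinates near an edge}
Fix an edge $E$. If $E\neq E_0$, take $X_E$ from Definition 3 and put $a=1$. If $E=E_0$, let $X_E$ be its midpoint and put $a=0.499$.

Place the origin at $LX_E$ and choose the $y$-axis parallel to $E^*$. Write $A_+$ and $A_-$ for the dual vertices of the faces above and below $E$, so that $A_+-A_-=(0,|E^*|)$. These axes differ from those of Lemma 4(b) by a rotation through an angle $o(1)$. Put
\[
H=0.495L,\qquad \delta(x)=aL-|x|,\qquad \theta(x)=e^{-1.41\delta(x)}+e^{-0.69L}.
\]
We work in the rectangle $|x|\le aL$, $|y|\le H$. It stays at a distance of order $L$ from the other dilated lines. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2$ in the variable $y$, with $x$ fixed. Functions on $[-H,H]$ are extended by zero.

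By Definition 3 there is $c>0$ such that every point with $|x|\le aL$ and $\bigl||y|-H\bigr|\le2$ is at distance at least $\min\{\delta(x),0.49L\}+cL$ from all dilated lines. After decreasing $c$, the same holds along the segment joining such a point to the point $LX_F$ in its face. This is because the distance to the boundary of a convex set is concave. In this region $\Gamma$ is within $o(L)$ of the dilated lines. So Lemma 2 and \eqref{det} give
\begin{equation}\label{top}
v\lesssim\theta(x)\ \text{ for }\bigl||y|-H\bigr|\le2,\qquad \nabla U(x,\pm H)=A_\pm+O(\theta(x)^2).
\end{equation}

Replacing $u$ by $-u$ does not change $U$, so we may assume that $u>0$ above the graph $y=q(x)$. Lemma 2 gives $v\lesssim e^{-|y-q(x)|}+e^{-c'L}$ in the rectangle, for some $c'>0$. Together with Lemma 1 and Lemma 4(b), this implies that, uniformly in $x$,
\begin{equation}\label{close}
\|u-g(\cdot-q(x))\|_{C^2[-H,H]}\to0,\qquad \|u_y-g'(\cdot-q(x))\|\to0,\qquad \|u_x\|\lesssim1 .
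\end{equation}

Put $r=\sqrt{2W(u)}-u_y$. Since $|u_y|\le\sqrt{2W(u)}\le1$, we have
\begin{equation}\label{Pr}
0\le P\le W(u)-\tfrac12u_y^2\le r .
\end{equation}
By \eqref{hess}, $U_{yy}=u_y\sqrt{2W(u)}+\frac12r^2-\frac12u_x^2$. Integrate $U_{xy}$ and $U_{yy}$ from $-H$ to $H$ and use \eqref{top}. For every $x$ we obtain
\begin{gather}
\langle u_x,u_y\rangle=O(\theta^2),\label{orth}\\
|E^*|=\sigma+\tfrac12\|r\|^2-\tfrac12\|u_x\|^2+O(\theta^2).\label{len}
\end{gather}

\subsection{Proof of Lemma 5}
We use a differential inequality for the norms of sections. This is a standard method for studying the ends of solutions (cf. [G]).

Let $\chi(y)$ be a smooth cutoff with bounded derivatives that equals $1$ for $|y|\le H-1$ and $0$ for $|y|\ge H$. Put $\Phi=\chi u_x$. Let $S_x=-d^2/dy^2+V_x$, where $V_x(y)=W''(u(x,y))$ for $|y|\le H$ and $V_x(y)=2$ otherwise. By \eqref{close}, $S_x$ differs from a translate of $S$ by a bounded operator of norm $o(1)$.

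The function $u_x$ solves $\Delta u_x=W''(u)u_x$. Therefore
\begin{equation}\label{evol}
\Phi_{xx}=S_x\Phi+s,\qquad s=2\chi'u_{xy}+\chi''u_x .
\end{equation}
Lemma 1, \eqref{top} and \eqref{orth} give
\begin{equation}\label{small}
\|s\|+\|u_x-\Phi\|+|\langle\Phi,u_y\rangle|\lesssim\theta .
\end{equation}

\begin{lemma}
For $|x|\le aL-1$,
\[
\|u_x\|+\sup_{|y|\le H}|u_x|+\|r\|\lesssim e^{-1.22\delta(x)}+e^{-0.69L}.
\]
\end{lemma}

\begin{proof}
The spectrum of $S$ shows that $\langle S\phi,\phi\rangle\ge\frac32\bigl(\|\phi\|^2-\langle\phi,g'\rangle^2/\sigma\bigr)$. By \eqref{close} and \eqref{small}, the product of $\Phi$ with $g'(\cdot-q(x))$ is $O(\theta)+o(1)\|\Phi\|$. So there is a constant $C_1$ such that, wherever $\|\Phi\|\ge C_1\theta$, equation \eqref{evol} gives
\[
\frac{d^2}{dx^2}\|\Phi\|\ge\frac{\langle\Phi_{xx},\Phi\rangle}{\|\Phi\|}\ge1.49\,\|\Phi\| .
\]
Let $b(x)=C_2\bigl(e^{-1.22aL}\cosh(1.22x)+e^{-0.69L}\bigr)$. Choose $C_2$ so large that $b\ge C_1\theta$ everywhere and $b\ge\|\Phi\|$ at $x=\pm aL$. Since $b''\le1.22^2b<1.49\,b$, the function $\|\Phi\|-b$ has no positive maximum. Hence $\|\Phi\|\le b$, which proves the estimate for $\|u_x\|$.

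Apply interior elliptic estimates to $u_x$ on unit squares, using \eqref{top} near $|y|=H$. This gives the same bound for $\sup|u_x|$ and for $\|u_{xx}\|$.

Finally, \eqref{AC} implies $r_y=\sqrt2\,ur+u_{xx}$. Multiply by $ur$ and integrate by parts:
\[
\int_{-H}^H\bigl(\tfrac12u_y+\sqrt2\,u^2\bigr)r^2\,dy=\Bigl[\tfrac12ur^2\Bigr]_{-H}^H-\langle ur,u_{xx}\rangle .
\]
By \eqref{close}, the coefficient on the left is at least $\frac13$. The boundary term is $O(\theta^2)$ by \eqref{top}. Therefore $\|r\|\lesssim\|u_{xx}\|+\theta$.
\end{proof}

Now apply \eqref{len} at $x=0$. If $E\ne E_0$, then $\delta(0)=L$, and $\|u_x\|$, $\|r\|$ and $\theta$ are all $\lesssim e^{-0.69L}$. If $E=E_0$, then $\delta(0)=0.499L$, and they are all $\lesssim e^{-0.608L}$. This proves Lemma 5. \qed

\subsection{Proof of Lemma 6}
Let $E=E_0$. We will find a section on which the term $\|r\|^2$ dominates all other error terms in \eqref{len}. The following lemma is proved in section 6.

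\begin{lemma}
For $|x|\le0.4L$ we have $P(x,q(x))\ge e^{-1.23(L/2-|x|)}$.
\end{lemma}

\emph{Step 1. Everything except the two lowest modes is negligible.}
Since $\delta\le0.499L$, integrating the estimate of Lemma 7 in $x$ gives
\begin{equation}\label{drift}
\sup_{|y|\le H}|u(x,y)-u(0,y)|\lesssim e^{-1.22\delta(x)}\qquad\text{for }|x|\le aL-1.
\end{equation}

Consider the fixed operator $S_0$. It is within $o(1)$ of a translate of $S$. So its spectral subspace $\mathcal N$ for the interval $(-\infty,1.995)$ is two-dimensional, and $\mathcal N$ is within $o(1)$ of the span of $g'(\cdot-q(0))$ and $\psi(\cdot-q(0))$.

Let $\Psi$ be the component of $\Phi$ orthogonal to $\mathcal N$. Rewrite \eqref{evol} as
\[
\Phi_{xx}=S_0\Phi+(V_x-V_0)\Phi+s .
\]
By \eqref{drift} and Lemma 7, $\|(V_x-V_0)\Phi\|\lesssim e^{-2.44\delta}\le\theta$. Hence, wherever $\Psi\ne0$,
\[
\frac{d^2}{dx^2}\|\Psi\|\ge1.995\,\|\Psi\|-C\theta .
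\]
We have $1.41^2<1.995$. So we can compare $\|\Psi\|$ with a large multiple of $e^{-1.41aL}\cosh(1.41x)+e^{-0.69L}$, as in the proof of Lemma 7. The result is
\begin{equation}\label{high}
\|\Psi\|\lesssim\theta\qquad\text{for }|x|\le aL-1 .
\end{equation}

\emph{Step 2. Choice of the section.}
By \eqref{drift} and \eqref{close}, $q(x)-q(0)=o(1)$ for $|x|\le0.4L$. To simplify the notation, shift $y$ so that $q(0)=0$, keeping the same sections. Fix a smooth function $\rho\ge0$, not identically zero, supported in $[-1,1]$. Put
\[
J(x)=\int\rho(y)P(x,y)\,dy .
\]
Lemma 1, Lemma 8 and \eqref{Pr} give
\begin{equation}\label{J}
e^{-1.23(L/2-|x|)}\lesssim J(x)\lesssim\|r(x,\cdot)\|\qquad\text{for }|x|\le0.4L .
\end{equation}

Let $x_0$ minimize $J$ on $[-0.4L,0.4L]$. By Lemma 7, $J(x_0)\le J(0)\lesssim e^{-0.608L}$. The first inequality in \eqref{J} then forces $|x_0|\le0.006L$. In particular,
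\[
J'(x_0)=0,\qquad \delta(x_0)\ge0.493L,\qquad \theta(x_0)\lesssim e^{-0.69L}.
\]

\emph{Step 3. On this section $u_x$ is negligible.}
By \eqref{AC}, $P_x=u_xu_{yy}-u_yu_{xy}$. After an integration by parts, the equation $J'(x_0)=0$ reads
\[
\langle\Phi,\xi\rangle=0,\qquad\text{where }\xi=2\rho u_{yy}+\rho'u_y .
\]
By \eqref{close}, $\xi$ converges in $L^2$ to $\xi_0=(\rho g'^2)'/g'$. This function satisfies
\[
\langle g',\xi_0\rangle=0,\qquad \langle\psi,\xi_0\rangle=-\int\rho\,g'^2\,(\psi/g')'\,dy<0,
\]
because $\psi/g'$ has positive derivative. Also, $\langle g',g'\rangle=\sigma>0$.

Consequently the functionals $\langle\cdot,u_y\rangle$ and $\langle\cdot,\xi\rangle$, taken at $x_0$, define an isomorphism $\mathcal N\to\R^2$ with uniformly bounded inverse. By \eqref{small} and \eqref{high}, both functionals are $O(\theta(x_0))$ on the vector $\Phi-\Psi\in\mathcal N$. Therefore $\|\Phi-\Psi\|\lesssim\theta(x_0)$, and
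\[
\|u_x(x_0,\cdot)\|\lesssim e^{-0.69L}.
\]

On the other hand, \eqref{J} gives $\|r(x_0,\cdot)\|\gtrsim e^{-0.615L}$. Substituting both estimates into \eqref{len} at $x_0$, we get
\[
|E_0^*|-\sigma\ge c\,e^{-1.23L}-C\,e^{-1.38L}.
\]
This proves Lemma 6 modulo Lemma 8. \qed

\section{Bounding the discrepancy from below}

It remains to prove Lemma 8. We keep the coordinates of section 5.1 for $E=E_0$. Fix $\eta>0$ with $8C_0\eta<10^{-4}$. By Lemma 4(b), applied to a thin rectangle, the graph $y=q(x)$ extends to $|x|\le(\frac12-\eta)L$ with the same properties.

\subsection{The equation for $P$}
Where $\nabla u\ne0$, let $\alpha$ be a local choice of the angle that $\nabla u$ makes with the $x$-axis. By \eqref{AC},
\[
\nabla P=(u_xu_{yy}-u_yu_{xy},\ u_yu_{xx}-u_xu_{xy})=|\nabla u|^2(\alpha_y,-\alpha_x).
\]
So $P$ satisfies the following equation, a two-dimensional form of the classical identity behind Modica's inequality:
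\begin{equation}\label{Peq}
\operatorname{div}\bigl(|\nabla u|^{-2}\nabla P\bigr)=0 .
\end{equation}

Consider the limiting equation
\begin{equation}\label{peq}
\operatorname{div}\bigl(g'(y)^{-2}\nabla p\bigr)=0 .
\end{equation}
For the function $w(y)=\cosh^{-3}(y/\sqrt2)$, both integrals in the Rayleigh quotient
\[
\int w'^2g'^{-2}\,dy\Big/\int w^2g'^{-2}\,dy
\]
converge, and the quotient equals $\frac32$. Cutting $w$ off, we find an interval $(-Y,Y)$ on which the first Dirichlet eigenvalue $\lambda^2$ of this quotient satisfies $0<\lambda<1.228$. Let $w_Y>0$ be the corresponding eigenfunction. Then $e^{\pm\lambda x}w_Y(y)$ solve \eqref{peq}.

Let $p>0$ be any solution of \eqref{peq} on $\R^2$ with $p(0,0)=1$ and $|\nabla p|\le C_0p$. Then $p(0,y)\ge c\,w_Y(y)$ for $|y|\le Y$, with $c>0$ independent of $p$. The maximum principle in the two half-strips $\{\pm x>0,\ |y|<Y\}$ gives $p(x,0)\ge c\,w_Y(0)e^{-1.228|x|}$. So there is a number $T$, independent of $p$, such that
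\begin{equation}\label{T}
p(\pm T,0)>e^{-1.229T}.
\end{equation}

We claim that, for large $j$, whenever $x$ and $x\pm T$ both have absolute value at most $(\frac12-\eta)L$,
\begin{equation}\label{step}
P(x\pm T,q(x\pm T))\ge e^{-1.229T}P(x,q(x)).
\end{equation}
Suppose this fails along a sequence of points $X_j=(x_j,q(x_j))$. By Lemma 1, a subsequence of the functions $P(X_j+\cdot)/P(X_j)$ converges, locally uniformly and weakly in $H^1_{\rm loc}$. The limit is a positive function $p$ with $p(0,0)=1$ and $|\nabla p|\le C_0p$. By \eqref{Peq} and Lemma 4(b), $p$ solves \eqref{peq}. Since $q'=o(1)$, the failure of \eqref{step} contradicts \eqref{T}.

\subsection{The area of a dual cell}
Let $O$ be an endpoint of $E_0$. By Lemma 4(a), the subdifferential of $\bar U$ at $O$ is a nondegenerate rhombus. Fix a closed disc $K$ in its interior.

For $\zeta\in K$, the function $\bar U(X)-\zeta\cdot X$ has a strict minimum at $O$, uniformly in $\zeta$. So for large $j$ the function $U(LX)/L-\zeta\cdot X$ has an interior minimum in the disc of radius $\eta$ around $O$. In other words, $\nabla U(B)\supset K$, where $B$ is the disc of radius $\eta L$ around $LO$. By \eqref{det},
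\[
\int_BP\ge2\operatorname{Area}(K).
\]
Hence $P\gtrsim L^{-2}$ at some point of $B$.

Let $|x|\le0.4L$, and let $O$ be the endpoint on the same side as $x$. Move from $x$ towards $LO$ by a multiple of $T$, to a point $x_1$ with $(\frac12-2\eta)L\le|x_1|\le(\frac12-\eta)L$. The point $(x_1,q(x_1))$ is within $4\eta L$ of every point of $B$. So Lemma 1 and the choice of $\eta$ give, for large $j$,
\[
P(x_1,q(x_1))\ge c\,L^{-2}e^{-4C_0\eta L}\ge e^{-10^{-4}L}.
\]
Now apply \eqref{step} repeatedly, going from $x_1$ back to $x$. Since $L/2-|x|\ge0.1L$, we obtain
\[
P(x,q(x))\ge e^{-1.229(L/2-|x|)-10^{-4}L}\ge e^{-1.23(L/2-|x|)} .
\]
This proves Lemma 8, and with it Theorems 1 and 2. \qed

\begin{thebibliography}{DKPW}

\bibitem[CGS]{CGS} L. Caffarelli, N. Garofalo, F. Seg\`ala, \emph{A gradient bound for entire solutions of quasi-linear equations and its consequences}, Comm. Pure Appl. Math. 47 (1994).

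\bibitem[CSW]{CSW} D. Campbell, J. Schonfeld, C. Wingate, \emph{Resonance structure in kink-antikink interactions in $\phi^4$ theory}, Physica D 9 (1983).

\bibitem[CM]{CM} O. Chodosh, C. Mantoulidis, \emph{The $p$-widths of a surface}, Publ. Math. IH\'ES 137 (2023).

\bibitem[DKP]{DKP} M. del Pino, M. Kowalczyk, F. Pacard, \emph{Moduli space theory for the Allen--Cahn equation in the plane}, Trans. Amer. Math. Soc. 365 (2013).

\bibitem[DKPW]{DKPW} M. del Pino, M. Kowalczyk, F. Pacard, J. Wei, \emph{Multiple-end solutions to the Allen--Cahn equation in $\R^2$}, J. Funct. Anal. 258 (2010).

\bibitem[FGKN]{FGKN} I. Frolov, D. Gorodkov, D. Korshunov, A. Nabutovsky, \emph{Geodesic nets on the Euclidean plane and closed geodesic nets on Riemannian surfaces}, arXiv preprint (2026).

\bibitem[G]{G} C. Gui, \emph{Symmetry of some entire solutions to the Allen--Cahn equation in two dimensions}, J. Differential Equations 252 (2012).

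\bibitem[HT]{HT} J. Hutchinson, Y. Tonegawa, \emph{Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory}, Calc. Var. Partial Differential Equations 10 (2000).

\bibitem[KLP]{KLP} M. Kowalczyk, Y. Liu, F. Pacard, \emph{The space of 4-ended solutions to the Allen--Cahn equation in the plane}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 29 (2012); arXiv:1106.1991.

\bibitem[KLPW]{KLPW} M. Kowalczyk, Y. Liu, F. Pacard, J. Wei, \emph{End-to-end construction for the Allen--Cahn equation in the plane}, Calc. Var. Partial Differential Equations 52 (2015).

\bibitem[LW]{LW} Y. Liu, J. Wei, \emph{Classification of finite Morse index solutions to the elliptic sine-Gordon equation in the plane}, Rev. Mat. Iberoam. 38 (2022); arXiv:1806.06921.

\bibitem[Ma]{Ma} C. Mantoulidis, \emph{Allen--Cahn min-max on surfaces}, J. Differential Geom. 117 (2021); arXiv:1706.05946.

\bibitem[Mo]{Mo} L. Modica, \emph{A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. 38 (1985).

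\bibitem[Sm]{Sm} P. Smyrnelis, \emph{Gradient estimates for semilinear elliptic systems and other related results}, Proc. Roy. Soc. Edinburgh Sect. A 145 (2015).

\bibitem[W]{W} K. Wang, \emph{Some remarks on the structure of finite Morse index solutions to the Allen--Cahn equation in $\R^2$}, NoDEA 24 (2017).

\bibitem[WW]{WW} K. Wang, J. Wei, \emph{Finite Morse index implies finite ends}, Comm. Pure Appl. Math. 72 (2019); arXiv:1705.06831.

\end{thebibliography}

\end{document}
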